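\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\epsilon}

\title[Maximal chaos in the Schwarzian field theory]{Real time correlation functions and maximal chaos in the Schwarzian field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Schwarzian field theory, defined as a probability measure on circle diffeomorphisms, is maximally chaotic. The correlation function of any number of cross-ratio observables extends analytically to real time. For large coupling $C$ we find its asymptotic form, uniformly up to the scrambling time $\log C+O(1)$. The answer is the Laplace transform of a quadratic form in independent gamma variables, with one term for each pair of crossing chords. For four points this proves the formula predicted by Maldacena, Stanford and Yang, and shows that the Lyapunov exponent equals $2\pi/\beta$. The proof uses a dual representation, obtained from the Kontorovich--Lebedev transform, in which the time parameters of a killed Brownian motion become Laplace variables and can be made complex.
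\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}
The Schwarzian field theory arises in physics as the low energy description of the Sachdev--Ye--Kitaev model and of Jackiw--Teitelboim gravity. Its field is an orientation preserving diffeomorphism $\phi:\R/2\pi\mathbb Z\to\R/\mathbb Z$, taken modulo M\"obius transformations, with the formal weight
\[
\exp\Big(C\int_0^{2\pi}\mathrm{Sch}(\tan\pi\phi,\theta)\,\dd\theta\Big).
\]
Here $C>0$ is the coupling, and the length $\beta=2\pi$ of the circle is the inverse temperature. Bauerschmidt, Losev and Wildemann \cite{BLW} constructed the theory as a finite measure on $C^1$ diffeomorphisms modulo $\mathrm{PSL}(2,\R)$. Their parameter is $\sigma^2=2\pi/C$. We normalize this measure and write $\E$ for the expectation. The natural observables are the cross-ratios
\[
G(s,t)=\frac{\pi\sqrt{\phi'(s)\phi'(t)}}{|\sin\pi(\phi(t)-\phi(s))|},
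\]
which are drawn as chords of the circle.

Losev \cite{Losev} computed the integer moments of non-crossing chords. To state the case that we need, put, for $k,l,a>0$,
\begin{gather*}
E_k=\frac{k^2}{2C},\qquad \mu(k)=\frac{8}{\pi^2}\,k\sinh(2\pi k),\qquad Z=\int_0^\infty e^{-2\pi E_k}\mu(k)\,\dd k,\\
w_a(k,l)=\frac{|\Gamma(\frac a2+\ii(l+k))\Gamma(\frac a2+\ii(l-k))|^2}{\pi^2(2C)^a\,\Gamma(a)}\;l\sinh(2\pi l).
\end{gather*}
By \cite[Theorem 1]{Losev}, for $0=\theta_0<\theta_1<\dots<\theta_{d+1}=2\pi$, positive integers $n_1,\dots,n_d$, any real $s$ and either sign,
\begin{equation}\label{Losev}
\E\prod_{r=1}^dG(s,s\pm\theta_r)^{n_r}
=\frac1Z\int_{\R_+^{d+1}}\mu(k_0)\prod_{r=1}^dw_{n_r}(k_{r-1},k_r)\prod_{r=0}^de^{-(\theta_{r+1}-\theta_r)E_{k_r}}\,\dd\boldsymbol k .
\end{equation}

The best known prediction about the theory concerns crossing chords in \emph{real time}. Take two perpendicular diameters, and continue their joint moment analytically so that one of them is rotated by an imaginary angle $\ii T$. The result is called an out-of-time-order correlation function. For large $C$ it should move away from its initial value like $C^{-1}e^{2\pi T/\beta}$, and it should decay around the \emph{scrambling time} $T=\frac{\beta}{2\pi}\log C$. The exponent $2\pi/\beta$ is the largest one allowed by the bound of Maldacena, Shenker and Stanford \cite{MSS}, so this behavior is called maximal chaos. Maldacena, Stanford and Yang \cite{MSY} derived it in perturbation theory and proposed a resummed formula for the transition. The rigorous works \cite{BLW,Losev,LosevLDP,LosevHT} deal with real angles, and we know of no earlier proof of these predictions. Our goal is to prove them, for any number of chords.

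The method comes from the work of Bryc, Kuznetsov, Wang and Weso{\l}owski \cite{BKWW} on the open KPZ equation. They used the Kontorovich--Lebedev transform to show that a Brownian motion killed at an exponential rate is dual to the continuous dual Hahn process: the times of either process are the Laplace variables of the other. The right hand side of \eqref{Losev} is an expression of the dual Hahn type. We apply the duality twice. First we invert \eqref{Losev} and describe the field $G$ by a killed Brownian motion, so that each chord becomes a temporary increase of the killing rate. Then we return to the dual side, where complex times cause no difficulty.

\subsection{Main results}
A \emph{diagram} is a partition of $\{1,\dots,2n\}$ into $n$ pairs, called chords. Chord $j$ has endpoints $j'<j''$ and a weight $a_j>0$. We write $i\prec j$ if $i'<j'<i''<j''$, so two chords cross exactly when one precedes the other. The correlation function of the diagram is
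\[
F_C(\theta)=\E\prod_{j=1}^nG(\theta_{j'},\theta_{j''})^{a_j},\qquad \theta_1<\dots<\theta_{2n}<\theta_1+2\pi .
\]
Let $\cT$ be the tube of all $z\in\mathbb C^{2n}$ with $\re z_1<\dots<\re z_{2n}<\re z_1+2\pi$. We call $\im z_r$ the real time of the point $r$.

\begin{theorem}\label{T1}
The function $F_C$ extends to a holomorphic function on $\cT$. For every $\gamma>0$, this extension is bounded uniformly in $C\ge1$ and in all $z\in\cT$ whose real parts are at mutual distances at least $\gamma$ on the circle.
\end{theorem}

For $z\in\cT$ put $d_j=z_{j''}-z_{j'}$ and $m_j=(z_{j'}+z_{j''})/2$, and define
\begin{equation}\label{PhiC}
\Phi_C(z)=\int_{\R_+^n}\exp\Big(-\sum_j2q_j\sin\frac{d_j}2-\frac1C\sum_{i\prec j}q_iq_j\sin(m_j-m_i)\Big)\prod_j\frac{q_j^{a_j-1}\dd q_j}{\Gamma(a_j)} .
\end{equation}
Since $0<\re d_j<2\pi$, and $0<\re(m_j-m_i)<\pi$ for $i\prec j$, all the sines have positive real parts. So the integral converges absolutely. For $T\in\R^n$, we denote by $z+\ii T$ the point obtained by adding $\ii T_j$ to both endpoints of each chord $j$.

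\begin{theorem}\label{T2}
Fix a diagram, a compact set $\mathcal A\subset\cT$ and $R\ge0$. As $C\to\infty$,
\[
F_C(z+\ii T)-\Phi_C(z+\ii T)\to0
\]
uniformly over $z\in\mathcal A$ and over $T\in\R^n$ with $\max_{i,j}|T_i-T_j|\le\log C+R$.
\end{theorem}

The growth before the scrambling time is too small to be seen in Theorem \ref{T2}, and the next result gives it with a small \emph{relative} error. Consider the crossing chords $\{1,3\}$ and $\{2,4\}$ with weights $a$ and $b$. For $T\in\R$ let
\[
f_C(T)=\frac1{N_C}F_C\big(0,\tfrac\pi2+\ii T,\pi,\tfrac{3\pi}2+\ii T\big),\qquad N_C=\E\,G(0,\pi)^{a+b}.
\]
Let $\xi,\xi'$ be independent standard gamma variables with shapes $a,b$. For $x>0$ put
\[
\cL(x)=\E\,e^{-x\xi\xi'}=x^{-a}\,U(a,1+a-b,1/x),
\]
where $U$ is Tricomi's confluent hypergeometric function.

\begin{theorem}\label{T3}
For all $C>0$ and $T\in\R$, the number $f_C(T)$ is real and
\begin{equation}\label{chaosbound}
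0<1-f_C(T)\le\frac{ab}{4C}\cosh T .
\end{equation}
For every $R\ge 0$,
\begin{equation}\label{relative}
\lim_{C\to\infty}\ \sup_{|T|\le\log C+R}\left|\frac{1-f_C(T)}{1-\cL\big(\frac{\cosh T}{4C}\big)}-1\right|=0 .
\end{equation}
\end{theorem}

Since $1-\cL(x)\sim abx$ as $x\downarrow0$, the upper bound in \eqref{chaosbound} is asymptotically an equality whenever $\log C-|T|\to\infty$. Thus the Lyapunov exponent is $1=2\pi/\beta$. The function $\cL$ is the one proposed in \cite{MSY}.

\subsection{Application to the scrambling time}

\begin{corollary}
Fix $y\in(0,1)$ and let $\cL(x_y)=y$. Then, as $C\to\infty$,
\[
\inf\{T\ge0:\ f_C(T)\le y\}=\log C+\log(8x_y)+o(1).
\]
\end{corollary}

\begin{proof}
The function $\cL$ is continuous and strictly decreasing from $1$ to $0$. By \eqref{relative}, $f_C(T)-\cL(\cosh T/4C)\to0$ uniformly on $[0,\log C+R]$ for every $R$. It remains to solve $\cosh T=4Cx_y$.
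\end{proof}

\begin{remark}
Divide the chords of a diagram into early ones, with $T_j=0$, and late ones, with $T_j=\log C+x$. Let $C\to\infty$ in Theorem \ref{T2}. If next $x\to-\infty$, the limit is $\prod_j(2\sin(d_j/2))^{-a_j}$. If instead $x\to+\infty$, the limit is the same product when no early chord crosses a late one, and it is zero otherwise. These are the pairing rules for commuting and for freely independent families, and \eqref{PhiC} interpolates between them. We make no claim about time differences larger than $\log C+O(1)$.
\end{remark}

\subsection*{Note on earlier work}
What is new here is the proof, not the prediction. Lam, Mertens, Turiaci and Verlinde \cite{LMTV} recovered the formula of \cite{MSY} by a formal limit of the $6j$-symbol expression of \cite{MTV}. Our argument does not use $6j$-symbols. Higher order functions were studied heuristically in \cite{HR}, \cite[Appendix C]{LMTV} and \cite{SYY}, and \eqref{PhiC} is what their shock wave picture suggests. The description of chords by a piecewise constant Liouville potential is due, at the level of formal path integrals, to Bagrets, Altland and Kamenev \cite{BAK}. The bound in Theorem \ref{T1} uses the chessboard argument of \cite{FILS}. The use of the Schwarz--Pick lemma in Theorem \ref{T3} follows \cite{MSS}.

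\subsection{Overview of the paper}
In Section \ref{S2} we describe the field by a killed Brownian motion and derive the dual representation. Theorem \ref{T1} is proved in Section \ref{S3}. In Section \ref{S4} we show that the operators of the dual representation converge to Mellin transforms, and we deduce Theorem \ref{T2}. In Section \ref{S5} we prove Theorem \ref{T3}. The Appendix contains the asymptotics of one Bessel integral.

\section{Killed Brownian motion and the dual representation}\label{S2}

\subsection{Kontorovich--Lebedev transform}
For $P>0$ consider the operator
\[
H_P=\frac1{8C}\big(-\partial_x^2+Pe^{2x}\big)
\]
on $L^2(\R)$. Its semigroup describes Brownian motion with variance $1/(4C)$ per unit time, killed at rate $Pe^{2x}/(8C)$. We use the following facts from \cite[Sections 2, 3 and 7]{BKWW}, where the spectral variable is $u=2k$. The transform
\[
\cK_Pf(k)=\mu(k)^{1/2}\int_\R f(x)K_{2\ii k}(\sqrt Pe^x)\,\dd x
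\]
is unitary from $L^2(\R)$ onto $L^2(\R_+,\dd k)$ and turns $H_P$ into multiplication by $E_k$. The kernel of $e^{-sH_P}$ is
\begin{equation}\label{heat}
p^P_s(x,y)=\int_0^\infty K_{2\ii k}(\sqrt Pe^x)K_{2\ii k}(\sqrt Pe^y)e^{-sE_k}\mu(k)\,\dd k>0 .
\end{equation}
We have $|K_{2\ii k}|\le K_0$, and for $a>0$
\begin{equation}\label{Mellin}
(4C)^{-a}\mu(l)\int_\R e^{ax}K_{2\ii k}(e^x)K_{2\ii l}(e^x)\,\dd x=w_a(k,l).
\end{equation}
For $\re z>0$ let $\vartheta_z=\cK_1^{-1}[\mu(k)^{1/2}e^{-zE_k}]$. Then $|\vartheta_z(x)|\le\text{const}\cdot K_0(e^x)$. For real $z$ this is a multiple of the Hartman--Watson function, and it is nonnegative.

Below, $c$ denotes constants that may change from line to line and, outside Section \ref{S5}, do not depend on $C$. Stirling's formula gives
\begin{equation}\label{wbound}
w_a(k,l)\le c\,C^{-a}(1+k+l)^a(1+|k-l|)^a .
\end{equation}
A Gaussian integral gives $Z=4\pi^{-2}C^{3/2}e^{\pi C}$. Hence the unit vector $\Omega=Z^{-1/2}\cK_1\vartheta_\pi$ satisfies
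\begin{equation}\label{Omega}
\Omega(k)^2=C^{-3/2}\,k\,(1-e^{-4\pi k})\,e^{-\pi(k-C)^2/C}.
\end{equation}

\begin{lemma}\label{Lmom}
For $a,\gamma,C_0>0$, the moments $\E\,G(s,s+\theta)^a$ are bounded uniformly in $s\in\R$, $\theta\in[\gamma,2\pi-\gamma]$ and $C\ge C_0$.
\end{lemma}

\begin{proof}
We may assume that $a$ is an integer. The function $\mu(k)w_a(k,l)$ is symmetric, so by \eqref{Losev} the moment is at most
\[
2\int_0^\infty\Omega(k)^2\int_k^\infty w_a(k,l)e^{-\gamma(E_l-E_k)}\,\dd l\,\dd k .
\]
If $k\ge C/2$, then $E_l-E_k\ge(l-k)/2$, and by \eqref{wbound} the inner integral is at most $c(k/C)^a$. If $k<C/2$, then $E_l-E_k\ge(l-k)^2/2C$, and the inner integral is bounded by a polynomial in $C$. Now use \eqref{Omega}.
\end{proof}

\subsection{The Markov process}
Put $X_\theta=\log(4C\,G(0,\theta))$ for $0<\theta<2\pi$. This process is continuous. The derivative of $-\cot\pi(\phi(\theta)-\phi(0))$ is a constant multiple of $e^{2X_\theta}$, so the addition formula for the sine gives
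\begin{equation}\label{GfromX}
G(s,t)=\frac{e^{X_s+X_t}}{\int_s^te^{2X_\theta}\,\dd\theta},\qquad 0<s<t<2\pi .
\end{equation}

\begin{proposition}\label{PMarkov}
For $0<\theta_1<\dots<\theta_d<2\pi$, the vector $(X_{\theta_1},\dots,X_{\theta_d})$ has the density
\begin{equation}\label{density}
\frac1Z\,\vartheta_{\theta_1}(x_1)\prod_{r=2}^dp^1_{\theta_r-\theta_{r-1}}(x_{r-1},x_r)\;\vartheta_{2\pi-\theta_d}(x_d).
\end{equation}
The law of the field $G$ is invariant under rotations and reflections of the circle.
\end{proposition}

\begin{proof}
This is the computation of \cite[Section 2]{BKWW}. Integrate $\prod_r(e^{x_r}/4C)^{n_r}$ against \eqref{density}, and insert the spectral formulas for $p^1$ and $\vartheta$. The bound $|K_{2\ii k}|\le K_0$ allows us to integrate over $\boldsymbol x$ first, and \eqref{Mellin} then gives the right hand side of \eqref{Losev}.

Now multiply both the law of $(X_{\theta_r})$ and \eqref{density} by $\prod_re^{x_r}$, and pass to the variables $y_r=e^{x_r}$. The two resulting measures have the same moments. The second has density at most $\text{const}\cdot\prod_rK_0(y_r)^2$, so it has exponential moments and is determined by its moments. This proves \eqref{density}.

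The same argument applies to $G(s,s\pm\theta)$ for any $s$. By \eqref{GfromX}, this process determines the whole field, which gives the invariance.
\end{proof}

\subsection{The dual representation}
For a set $S$ of chords let $\cH_S=L^2(\R\times\R_+^S,\dd x\,\dd\boldsymbol p)$ and $P_S=1+\sum_{j\in S}p_j$. Inner products are antilinear in the first argument. Let $H$ act on $\cH_S$ as $H_{P_S}$ for each fixed $\boldsymbol p$. For $j\notin S$ define an unbounded operator from $\cH_S$ to $\cH_{S\cup\{j\}}$ by
\[
V_jf=e^{a_jx}\rho_{a_j}(p_j)^{1/2}f,\qquad \rho_a(p)=\frac{p^{a-1}}{(8C)^a\Gamma(a)} .
\]
Applying $\cK_{P_S}$ for each $\boldsymbol p$, we identify $\cH_S$ with $L^2(\R_+\times\R_+^S,\dd k\,\dd\boldsymbol p)$, and we call this the dual side. There $H$ is multiplication by $E_k$. By Fubini's theorem, on functions with bounded support in $k$ the operator $V_j$ has the kernel $A_{a_j}(k,l;P_S,p_j)$, where
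\begin{equation}\label{A}
A_a(k,l;P,p)=\big(\mu(k)\mu(l)\rho_a(p)\big)^{1/2}\int_\R e^{ax}K_{2\ii k}(\sqrt Pe^x)K_{2\ii l}(\sqrt{P+p}\,e^x)\,\dd x .
\end{equation}

\begin{lemma}\label{Liso}
\textup{(i)} For $s>0$ the operator $e^{-sH}V_j$ is bounded. On the dual side, $(e^{-sH}V_j)^*(e^{-sH}V_j)$ is multiplication by $M_{2s}(k)$, where
\[
M_s(k)=\int_0^\infty w_{a_j}(k,l)e^{-sE_l}\,\dd l .
\]
\textup{(ii)} For $P>0$ and $\psi\in L^2(\R_+^2)$ with bounded support,
\[
\iint\Big|\int A_a(k,l;P,p)\psi(k,l)\,\dd k\Big|^2\dd l\,\dd p=\iint w_a(k,l)|\psi(k,l)|^2\,\dd k\,\dd l .
\]
\end{lemma}

\begin{proof}
Translating $x$ by $\frac12\log P$ and dividing $p$ by $P$, we reduce both statements to $S=\emptyset$, $P=1$. Write $a=a_j$. Macdonald's formula \cite[\S13.71]{Watson} states that
\[
K_{2\ii k}(e^x)K_{2\ii k}(e^y)=\int_\R\Lambda(x,y,v)K_{2\ii k}(e^v)\,\dd v,
\]
where $\Lambda(x,y,v)=\frac12\exp\big(-\frac12(e^{v+x-y}+e^{v+y-x}+e^{x+y-v})\big)$. Inserting it into \eqref{heat}, we get
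\[
p_s^{1+p}(x,y)=\int_\R\Lambda(x,y,v)\exp\big(-\tfrac p2e^{x+y-v}\big)\vartheta_s(v)\,\dd v .
\]
Therefore the nonnegative kernel of $V_j^*e^{-sH}V_j$ is
\begin{align*}
e^{a(x+y)}\int_0^\infty p_s^{1+p}(x,y)\rho_a(p)\,\dd p&=(4C)^{-a}\int_\R\Lambda(x,y,v)e^{av}\vartheta_s(v)\,\dd v\\
&=\int_0^\infty K_{2\ii k}(e^x)K_{2\ii k}(e^y)M_s(k)\mu(k)\,\dd k .
\end{align*}
The second line is Parseval's identity for $\Lambda(x,y,\cdot)$ and $e^{av}\vartheta_s(v)$, combined with \eqref{Mellin}. The function $M_s$ is bounded by \eqref{Mellin}, since $|K_{2\ii k}|\le K_0$. This proves (i) on $C_c(\R)$. As the kernels are nonnegative, the integrals converge absolutely on all of $L^2(\R)$ and give the bounded extension.

Fix $\varphi\in L^2(\R_+)$ with bounded support. By (i), the two sides of
\[
\int\Big|\int A_a(k,l;1,p)\varphi(k)\,\dd k\Big|^2\dd p=\int w_a(k,l)|\varphi(k)|^2\,\dd k
\]
have the same integral against $e^{-sE_l}\dd l$ for every $s>0$. So they agree for almost every $l$. Apply this to a countable family of $\varphi$ that contains a dense $\mathbb Q[\ii]$-linear subspace of each $L^2[0,m]$. Since $A_a$ is locally bounded in $k$, Fatou's lemma extends the identity to all $\varphi$, outside one null set of $l$. Integration over $l$ gives (ii).
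\end{proof}

Put $W_{j'}=V_j$ and $W_{j''}=V_j^*$. Each of these acts on the space $\cH_S$, where $S$ is the set of chords that have been opened and not yet closed. Let $\cT_0=\{z\in\cT:\ \re z_1>0,\ \re z_{2n}<2\pi\}$.

\begin{proposition}\label{Pdual}
The formula
\begin{equation}\label{dual}
F_C(z)=\frac1Z\big\langle\vartheta_{2\pi-\bar z_{2n}},\,W_{2n}e^{-(z_{2n}-z_{2n-1})H}W_{2n-1}\cdots e^{-(z_2-z_1)H}W_1\vartheta_{z_1}\big\rangle
\end{equation}
holds at real points of $\cT_0$. Its right hand side is holomorphic on $\cT_0$, and it is bounded when $\re z$ stays in a compact set of such real points.
\end{proposition}

\begin{proof}
By \eqref{GfromX} and the gamma integral,
\[
G(s,t)^a=e^{aX_s+aX_t}\int_0^\infty\exp\Big(-\frac p{8C}\int_s^te^{2X_\theta}\,\dd\theta\Big)\rho_a(p)\,\dd p .
\]
Use this for every chord. For fixed $\boldsymbol p$, the effect of chord $j$ is to add $p_j$ to the parameter $P$ between its endpoints. Proposition \ref{PMarkov}, the Feynman--Kac formula and Tonelli's theorem give \eqref{dual} for real $z$.

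Locally in $\re z$ we can take a factor $e^{-sH}$, with a fixed $s>0$, from each side of each $W_r$. The operators $e^{-sH}W_re^{-sH}$ are bounded by Lemma \ref{Liso}. The remaining factors are holomorphic in $z$ and bounded uniformly in $\im z$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

By rotation invariance and the identity theorem, \eqref{dual} depends only on the differences $z_r-z_1$. It therefore extends to $\cT$. For the same reason, the extension does not change if we replace $z_1$ by $z_1+2\pi$ and relabel the points cyclically. We may thus think of a diagram as drawn on the circle, with a real time attached to each point. The empty diagram has $F_C=1$.

Suppose that $z\in\cT_0$ and $\re z_r\ne\pi$ for all $r$. We \emph{double} the half $\{\re z<\pi\}$ as follows. Keep its points and add their mirror images $2\pi-\bar z_r$, which have the same real times. Keep each chord with both ends in this half, and add its mirror image. Join every remaining point to its own mirror image, using the weight of its old chord. Let $F'$ be the correlation function of the new diagram, and let $F''$ be obtained in the same way from the other half.

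If we split \eqref{dual} at the angle $\pi$, it takes the form $Z^{-1}\langle\Psi'',\Psi'\rangle$. By \eqref{dual} again, $\|\Psi'\|^2=ZF'$ and $\|\Psi''\|^2=ZF''$. Hence
\begin{equation}\label{RP}
F',F''\ge0,\qquad |F_C(z)|^2\le F'F'' .
\end{equation}
By rotation invariance, this holds for every diameter that avoids the points.

Now let the real parts of $z$ be $\gamma$-separated. Divide the circle into $Q$ equal cells of length $\ell<\gamma$, where $Q\ge2$ is a power of two depending only on $\gamma$. Rotate the cells so that all points are at distance at least $\ell/4n$ from the cell boundaries. Consider all diagrams with the following property: each cell is empty or contains one point, whose position within the cell, real time and weight are those of some $z_r$ or of its mirror image. This class is finite and contains our diagram. It is closed under doubling across any diameter through cell boundaries.

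Choose a diagram in the class that maximizes $|F_C|$. By \eqref{RP}, both of its doubles are maximizers as well. Suppose that a maximizer has a block of $m\le Q/2$ consecutive cells in which neighboring cells are mirror images of each other. Cut at one end of the block and double the half that contains it. This gives a maximizer with such a block of $2m$ cells. Starting from $m=1$, we reach $m=Q$.

The last maximizer is either empty, or it has $Q$ points with a common real time and a common weight $a$. In the second case we can translate the real time to zero. The correlation function is then the expectation of a product of $Q/2$ factors $G(s,t)^a$, with $s$ and $t$ at distance at least $\ell/2n$. By H\"older's inequality and Lemma \ref{Lmom}, it is bounded by a constant depending only on $\gamma$, $n$ and the weights. \qed

\section{Proof of Theorem \ref{T2}}\label{S4}

\subsection{Reduction to smeared correlation functions}
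It suffices to show that every sequence $C\to\infty$, with admissible $T=T(C)$, has a subsequence along which the conclusion holds.

Adding a constant to all $T_j$ changes neither $F_C$ nor $\Phi_C$. Consider the interval of length $\frac14\log C$ that starts at the midpoint of $[\min T_j,\max T_j]$. It contains a point at distance at least $\log C/(8n+8)$ from every $T_j$. Taking this point as the origin, we get
\begin{equation}\label{Trange}
|T_j|\to\infty,\qquad |T_j|\le\tfrac34\log C+R .
\end{equation}
Passing to a subsequence, we may assume that the signs $\eps_j$ of $T_j$ are constant and that the finite limits
\[
\lambda_{ij}=\lim C^{-1}e^{|T_i-T_j|}
\]
exist. By \eqref{Trange}, $\lambda_{ij}=0$ if $\eps_i=\eps_j$. By dominated convergence, $\Phi_C(z+\ii T)$ converges locally uniformly to
\begin{equation}\label{Phi}
\Phi(z)=\int_{\R_+^n}\exp\Big(-\sum_j2q_j\sin\frac{d_j}2+\frac\ii2\sum_{i\prec j}\eps_i\lambda_{ij}e^{\ii\eps_i(m_j-m_i)}q_iq_j\Big)\prod_j\frac{q_j^{a_j-1}\dd q_j}{\Gamma(a_j)} .
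\end{equation}
The integral of the modulus of the integrand is at most $\prod_j(2\sin(\re d_j/2))^{-a_j}$.

Fix a real point $\theta\in\cT_0$. Let $\eta_1,\dots,\eta_{2n}$ be Schwartz functions whose Fourier transforms $\hat\eta_r(\nu)=\int\eta_r(t)e^{\ii t\nu}\dd t$ vanish outside some interval $[-L,L]$. We will prove that
\begin{equation}\label{goal}
I_C:=\int_{\R^{2n}}F_C(\theta+\ii t+\ii T)\prod_r\eta_r(t_r)\,\dd t\ \longrightarrow\ \int_{\R^{2n}}\Phi(\theta+\ii t)\prod_r\eta_r(t_r)\,\dd t .
\end{equation}
This is enough. Indeed, by Theorem \ref{T1} the functions $F_C(\cdot+\ii T)$ form a normal family, and they are uniformly bounded on $\theta+\ii\R^{2n}$. By \eqref{goal}, every limit point agrees with $\Phi$ on $\theta+\ii\R^{2n}$, and hence on $\cT$.

\subsection{Localization in energy}
From now on we work on the dual side. For $g\in C_c(\R)$ let $V_j[g]$ be the operator with the kernel $g(E_l-E_k)A_{a_j}(k,l;P_S,p_j)$. Put
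\[
W_{j'}[g]=V_j[g],\qquad W_{j''}[g]=V_j[g^*]^*,\qquad\text{where } g^*(\nu)=\overline{g(-\nu)} .
\]
In both cases the kernel of $W_r$ is multiplied by $g$, evaluated at the outgoing energy minus the incoming energy. For an endpoint $r$ of chord $j$ define
\[
g_r^0(\nu)=\hat\eta_r(\nu)e^{(\theta_r-\pi)\nu},\qquad g_r(\nu)=g_r^0(\nu)e^{\ii T_j\nu},
\]
and let $B_C=W_{2n}[g_{2n}]\cdots W_1[g_1]$.

By Lemma \ref{Liso}(ii),
\[
\|V_j[g]f\|^2=\iint|f(k,\boldsymbol p)|^2\Big(\int|g(E_l-E_k)|^2w_{a_j}(k,l)\,\dd l\Big)\dd k\,\dd\boldsymbol p .
\]
Each factor of $B_C$ changes the energy by at most $L$. So it changes $k$ by at most $4L$ as long as $k\ge C/2$. With \eqref{wbound} we obtain, for large $C$ and all $m>0$,
\begin{equation}\label{Bbounds}
\|B_C1_{[0,m]}\|\le c(1+m+C)^c,\qquad \|B_C1_{[2C/3,\,3C/2]}\|\le c .
\end{equation}

In \eqref{dual}, the imaginary parts of $z$ replace $W_r$ by $e^{\ii(\im z_r)H}W_re^{-\ii(\im z_r)H}$. Integration against $\eta_r$ thus multiplies the kernel of $W_r$ by $\hat\eta_r(\nu)e^{\ii T_j\nu}$, where $\nu$ is the change of energy. Write $\vartheta_{\theta_1}$ as the sum of its restrictions to the intervals $m\le k<m+1$. For each summand all the intermediate vectors have bounded energy, so the factors $e^{-(\theta_{r+1}-\theta_r)H}$ can be absorbed in the kernels. This produces the factors $e^{(\theta_r-\pi)\nu}$ and gives
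\[
I_C=\langle\Omega,B_C\Omega\rangle .
\]
The sum over $m$ converges by \eqref{Omega} and \eqref{Bbounds}.

Fix $\chi\in C_c(\R)$ with $\chi\ge0$ and $\int\chi=1$, and put $\chi_K=\chi(\cdot-K)$. We will show that there is a number $I$ such that
\begin{equation}\label{local}
\int(B_C\chi_K)(k)\,\dd k\to I\qquad\text{for every sequence }K=C+O(\sqrt C).
\end{equation}
Let us check that this implies $I_C\to I$. Write $\Omega=\int_\R\chi_K\Omega\,\dd K$ and fix $u>0$. By \eqref{Omega} and \eqref{Bbounds}, the part with $|K-C|>u\sqrt C$ contributes to $I_C$ an amount whose upper limit tends to zero as $u\to\infty$. For $|K-C|\le u\sqrt C$ we have $\Omega(K+\omega)/\Omega(K)\to1$, uniformly in $K$ and in bounded $\omega$. Since $B_C$ moves supports by a bounded distance, \eqref{Bbounds} and \eqref{local} give
\[
\langle\Omega,B_C(\chi_K\Omega)\rangle=\Omega(K)^2(I+o(1))
\]
uniformly in these $K$. As $\int\Omega^2=1$, letting $C\to\infty$ and then $u\to\infty$ proves the claim.

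\subsection{The limit of the operators}
Fix a sequence $K=C+O(\sqrt C)$. Put $\delta_j=e^{|T_j|}/2C$. By \eqref{Trange},
\[
\delta_j\to0,\qquad C\delta_j\to\infty,\qquad\text{and}\quad C\delta_i\delta_j\to\lambda_{ij}/4\ \text{ if }\eps_i\ne\eps_j .
\]
Let $P_S^\pm=1+\sum_{j\in S,\,\eps_j=\pm}p_j$. We identify $\cH_S$ with a subspace of $L^2(\R\times\R_+^S,\dd\omega\,\dd\boldsymbol q)$ by the isometry $f\mapsto\tilde f$, where
\begin{equation}\label{gauge}
f(k,\boldsymbol p)=\Big(\frac{P_S^+}{P_S^-}\Big)^{\ii K}\prod_{j\in S}\delta_j^{-1/2}\,\tilde f(\omega,\boldsymbol q),\qquad k=K+\omega,\quad p_j=\delta_jq_j .
\end{equation}
For $\eps=\pm1$ define
\begin{equation}\label{b}
b_{a,\eps}(\nu)=\frac{\Gamma(\frac a2+\ii\eps\nu)}{2\pi\sqrt{\Gamma(a)}}\,e^{\pi\nu/2-\ii\eps\pi a/4},\qquad b_j=b_{a_j,\eps_j}.
\end{equation}
Let $V_j^\infty[g]$ be the operator which maps $(\omega,\boldsymbol q)$ to $(\omega',\boldsymbol q,q_j)$ with the kernel
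\begin{equation}\label{Vinfty}
g(\nu)\,b_j(\nu)\,q_j^{-1/2-\ii\eps_j\nu}\exp\Big(-\frac{\ii\eps_j}4\,q_j\sum_{i\in S}\lambda_{ij}q_i\Big),\qquad\nu=\omega'-\omega .
\end{equation}

\begin{lemma}\label{Lstrong}
Let $g(\nu)=g^0(\nu)e^{\ii T_j\nu}$ with a fixed $g^0\in C_c(\R)$. Under the identification \eqref{gauge}, we have $V_j[g]\to V_j^\infty[g^0]$ and $V_j[g]^*\to V_j^\infty[g^0]^*$, strongly on the vectors supported in any fixed bounded interval of $\omega$.
\end{lemma}

\begin{proof}
Write $a=a_j$, $\eps=\eps_j$, $k=K+\omega$, $l=K+\omega'$, $p=\delta_jq_j$ and $P=P_S$. In the coordinates \eqref{gauge}, the kernel of $V_j$ is
\[
\tilde A=\delta_j^{1/2}A_a(k,l;P,p)\,(1+p/P_S^\eps)^{-\ii\eps K}.
\]
We factor $V_j[g]=J_CD_C$, where
\begin{align*}
D_Cf(\omega,\omega',\boldsymbol q)&=g(E_l-E_k)e^{-\ii T_j\nu}w_a(k,l)^{1/2}f(\omega,\boldsymbol q),\\
J_C\psi(\omega',\boldsymbol q,q_j)&=\int\tilde A\,e^{\ii T_j\nu}w_a(k,l)^{-1/2}\psi(\omega,\omega',\boldsymbol q)\,\dd\omega .
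\end{align*}
The kernels are set to zero unless $k,l>0$. By Lemma \ref{Liso}(ii), $J_C$ extends to a contraction from $L^2(\R^2\times\R_+^S)$ to $L^2(\R\times\R_+^{S\cup\{j\}})$. It commutes with multiplication by functions of $\omega'$.

For bounded $\omega,\omega'$ we have $E_l-E_k=\nu+O(C^{-1/2})$, while $T_j=O(\log C)$. By Lemma \ref{LA}, $w_a(k,l)\to2\pi|b_j(\nu)|^2$. So the multiplier in $D_C$ converges to $\sqrt{2\pi}\,g^0(\nu)|b_j(\nu)|$, uniformly when $\omega$ or $\omega'$ is restricted to a bounded interval. On such a set it has bounded support, so the corresponding restrictions of $D_C$ converge in norm.

Next, $2Cp=e^{|T_j|}q_j$ and $(1+p/P)^{\ii(l-K)}\to1$. Hence Lemma \ref{LA} gives, uniformly on compact sets of $\omega,\omega'\in\R$ and $q_i,q_j\in(0,\infty)$,
\begin{equation}\label{twoterms}
\tilde Ae^{\ii T_j\nu}=b_{a,\eps}(\nu)q_j^{-1/2-\ii\eps\nu}e^{\ii\Theta}+b_{a,-\eps}(\nu)q_j^{-1/2+\ii\eps\nu}e^{2\ii T_j\nu}e^{\ii\Theta'}+o(1).
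\end{equation}
Here $\Theta$ and $\Theta'$ are real and do not depend on $\omega,\omega'$. With $y=P-P_S^\eps=\sum_{i\in S,\,\eps_i\neq\eps}\delta_iq_i$,
\[
\Theta=\eps K\log\frac{1+p/P}{1+p/P_S^\eps}=\eps K\log\Big(1-\frac{yp}{P(P_S^\eps+p)}\Big)\ \longrightarrow\ -\frac\eps4\,q_j\sum_{i\in S}\lambda_{ij}q_i .
\]
Test $J_C$ between continuous functions of compact support, and integrate over $\omega$ first. Since $|T_j|\to\infty$, the second term of \eqref{twoterms} disappears by the Riemann--Lebesgue lemma. So $J_C$ converges weakly to the operator $J$ with the kernel
\[
\frac1{\sqrt{2\pi}}\,\frac{b_j(\nu)}{|b_j(\nu)|}\,q_j^{-1/2-\ii\eps\nu}\exp\Big(-\frac{\ii\eps}4\,q_j\sum_{i\in S}\lambda_{ij}q_i\Big).
\]
Up to factors of modulus one, $J$ is the Mellin transform from $\omega$ to $q_j$. It is therefore unitary. Contractions that converge weakly to a unitary operator converge strongly, and so do their adjoints. Combining this with the convergence of $D_C$ proves the lemma.
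\end{proof}

The function $g_r^*$ is of the form required by the lemma whenever $g_r$ is. All vectors that occur in $B_C\chi_K$ are supported in one bounded interval of $\omega$, and there the factors are uniformly bounded. Hence \eqref{local} holds with $I=\int(B^\infty\chi)(\omega)\,\dd\omega$, where $B^\infty$ is the product of the limiting operators.

\subsection{Evaluation of the limit}
The kernels \eqref{Vinfty} are convolution kernels in $\omega$. After the Fourier transform in $\omega$, the operator $B^\infty$ becomes multiplication by a continuous function, and $I$ is the value of this function at zero.

Let us collect the exponential factors from \eqref{Vinfty} for a pair of chords with $\eps_i=-\eps_j$. Disjoint chords give no factor. For nested chords, the factors from the two ends of the inner chord cancel. If $i\prec j$, then the opening of $j$ and the closing of $i$ each give $\exp(\ii\eps_i\lambda_{ij}q_iq_j/4)$. With $q_j=e^{u_j}$ we obtain
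\begin{equation}\label{I}
I=\int_{\R^n}\prod_j\alpha_j(u_j)\beta_j(u_j)\,\exp\Big(\frac\ii2\sum_{i\prec j}\eps_i\lambda_{ij}e^{u_i+u_j}\Big)\dd\boldsymbol u,
\end{equation}
where
\[
\alpha_j(u)=\int g^0_{j'}(\nu)b_j(\nu)e^{-\ii\eps_j\nu u}\,\dd\nu,\qquad
\beta_j(u)=\int g^0_{j''}(-\nu)\overline{b_j(\nu)}e^{\ii\eps_j\nu u}\,\dd\nu .
\]
These functions are entire, and they decay faster than any power, uniformly in horizontal strips.

Denote by $m_j^0,d_j^0$ the values of $m_j,d_j$ at $z=\theta$. In the integrand of \eqref{I}, replace $u_j$ by $u_j-\ii s\eps_j(m_j^0-\pi)$, where $0\le\re s\le1$. The $(i,j)$ term in the exponent is then multiplied by $e^{\ii\eps_is(m_j^0-m_i^0)}$. Its real part stays nonpositive, because $0<m_j^0-m_i^0<\pi$. So the integral is continuous in the strip $0\le \re s\le1$ and holomorphic inside it. It does not depend on $\im s$, which only translates $\boldsymbol u$. Hence it is constant, and we may take $s=1$.

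After this shift, the factor $g^0_{j'}(\nu)$ becomes $\hat\eta_{j'}(\nu)e^{-d_j^0\nu/2}$, and $g^0_{j''}(-\nu)$ becomes $\hat\eta_{j''}(-\nu)e^{-d_j^0\nu/2}$. Insert the integrals that define $\hat\eta_r$, and put $z=\theta+\ii t$. Since $0<d_j^0<2\pi$, we can use Fubini's theorem and the inversion formula
\[
\frac1{2\pi}\int_\R\Gamma(\tfrac a2\pm\ii\nu)\,y^{\mp\ii\nu}\,\dd\nu=y^{a/2}e^{-y},\qquad|\arg y|<\tfrac\pi2 .
\]
It shows that the shifted product $\alpha_j\beta_j$ equals
\[
\frac1{\Gamma(a_j)}\iint\eta_{j'}(t_{j'})\eta_{j''}(t_{j''})\,(y_+y_-)^{a_j/2}e^{-y_+-y_-}\,\dd t_{j'}\dd t_{j''},
\]
where $y_\pm=q_je^{\pm\ii\eps_j(\pi-d_j)/2}$ and now $q_j=\exp(u_j-\eps_j\im m_j)$. We have
\[
y_+y_-=q_j^2,\qquad y_++y_-=2q_j\sin\frac{d_j}2,
\]
and, for $\eps_i=-\eps_j$,
\[
e^{u_i+u_j}e^{\ii\eps_i(m_j^0-m_i^0)}=q_iq_je^{\ii\eps_i(m_j-m_i)} .
\]
For fixed $t$, the integral over $\boldsymbol u$ is therefore \eqref{Phi}. The bound stated after \eqref{Phi} justifies the exchange of the integrals over $t$ and $\boldsymbol u$. So $I$ equals the right hand side of \eqref{goal}, and Theorem \ref{T2} is proved. \qed

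\section{Proof of Theorem \ref{T3}}\label{S5}

Until the last paragraph, $C$ is fixed. For $0<\re\zeta<\pi$ let
\[
f(\zeta)=F_C(0,\zeta,\pi,\pi+\zeta)/N_C,
\]
so that $f_C(T)=f(\frac\pi2+\ii T)$. Reflection invariance gives $f(\pi-\zeta)=f(\zeta)$ for real $\zeta$, and hence in the whole strip.

\begin{lemma}\label{Lone}
We have $|f|\le1$.
\end{lemma}

\begin{proof}
Let $\re\zeta=\theta$. Translate the points so that $\re z_1=(\pi-\theta)/2$ and $\re z_2=(\pi+\theta)/2$, and apply \eqref{RP}. Then
\[
F'=Z^{-1}\big\|e^{-(\pi-z_2)H}V_2\,e^{-(z_2-z_1)H}V_1\vartheta_{z_1}\big\|^2 .
\]
By Lemma \ref{Liso}(i), applied twice, this does not depend on the imaginary parts of $z_1,z_2$. Therefore
\[
F'=\E\,G\big(\tfrac{\pi-\theta}2,\tfrac{3\pi+\theta}2\big)^a\,G\big(\tfrac{\pi+\theta}2,\tfrac{3\pi-\theta}2\big)^b .
\]
By continuity of $G$ and Lemma \ref{Lmom}, $F'\to N_C$ as $\theta\downarrow0$. The same holds for $F''$. Thus the supremum of $|f|$ on the lines $\re\zeta=\theta$ and $\re\zeta=\pi-\theta$ is at most $1+o(1)$. By Proposition \ref{Pdual}, $f$ is bounded between these lines, and the three lines theorem ends the proof.
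\end{proof}

\begin{lemma}\label{Lslope}
As $\theta\downarrow0$, we have $(1-f(\theta))/\theta\to ab/4C$.
\end{lemma}

\begin{proof}
Put $s=\pi/2$, $t=3\pi/2$ and $G_\theta=G(s+\theta,t+\theta)$ for $0\le\theta\le\pi/4$. By reflection invariance the pair $(G_0,G_\theta)$ is exchangeable, so
\begin{equation}\label{exch}
N_C(1-f(\theta))=\tfrac12\,\E\big[(G_\theta^a-G_0^a)(G_\theta^b-G_0^b)\big].
\end{equation}
By \eqref{GfromX}, the difference $D_\theta=\log G_\theta-\log G_0$ equals
\[
(X_{s+\theta}-X_s)+(X_{t+\theta}-X_t)-\int_0^\theta Y_u\,\dd u,\qquad Y_u=\frac{e^{2X_{t+u}}-e^{2X_{s+u}}}{\int_{s+u}^{t+u}e^{2X_v}\,\dd v}.
\]
The kernel $p^1$ is dominated by the Brownian transition density. So \eqref{density} and the Cauchy--Schwarz inequality show that, for $\pi/4\le u<v\le7\pi/4$, the density of $X_v-X_u$ is at most $c$ times the centered Gaussian density with variance $(v-u)/4C$. By Jensen's inequality,
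\[
|Y_u|\le\pi^{-2}\int_{s+u}^{t+u}\big(e^{2(X_{t+u}-X_v)}+e^{2(X_{s+u}-X_v)}\big)\dd v .
\]
Hence $Y_u$ and $D_\theta/\sqrt\theta$ are bounded in every $L^p$. The product in \eqref{exch} lies between $0$ and $abD_\theta^2\max(G_0,G_\theta)^{a+b}$. After division by $\theta$ it is therefore uniformly integrable.

On $[\pi/4,7\pi/4]$, the law of $X$ is absolutely continuous with respect to that of a Brownian motion with variance $1/4C$ per unit time and a Gaussian starting point. Normalized Brownian increments over shrinking intervals are asymptotically independent of the path, and this property survives an absolutely continuous change of measure. So $(G_0,D_\theta/\sqrt\theta)$ converges in law to $(G_0,\mathcal N)$, where $\mathcal N$ is an independent centered Gaussian variable with variance $1/2C$. Consequently \eqref{exch}, divided by $\theta$, tends to $\frac12ab\,\E[G_0^{a+b}]\,\E[\mathcal N^2]=abN_C/4C$.
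\end{proof}

The sine maps the strip $0<\re\zeta<\pi$ onto the right half-plane, and it identifies only $\zeta$ with $\pi-\zeta$. So $1-f(\zeta)=h(\sin\zeta)$ for a function $h$ holomorphic in that half-plane. In particular,
\[
1-f_C(T)=h(\cosh T).
\]
The function $h$ is real on $(0,1]$, and hence on $(0,\infty)$. By the two lemmas it is not constant and $\re h\ge0$, so $\re h>0$. The Schwarz--Pick lemma gives $xh'(x)\le h(x)$ for $x>0$. Thus $h(x)/x$ is nonincreasing, and by Lemma \ref{Lslope} its limit at zero is $ab/4C$. This proves \eqref{chaosbound}. It also shows that
\[
\varrho_C(T)=\frac{4C\,(1-f_C(T))}{ab\cosh T}\in(0,1]
\]
is a nonincreasing function of $|T|$.

Now let $C\to\infty$. Theorem \ref{T2} for one chord gives $N_C\to2^{-a-b}$. For our four points, \eqref{PhiC} equals $2^{-a-b}\cL(\cosh T/4C)$. So Theorem \ref{T2} gives
\begin{equation}\label{absolute}
\sup_{|T|\le\log C+R}\big|f_C(T)-\cL(\cosh T/4C)\big|\to0 .
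\end{equation}
Fix $R'>0$ and put $x=e^{-R'}/8$. In the range $\log C-R'\le|T|\le\log C+R$, the denominator in \eqref{relative} is bounded away from zero, and \eqref{absolute} suffices. In the range $|T|\le\log C-R'$, monotonicity and \eqref{absolute} give
\[
1\ge\varrho_C(T)\ge\varrho_C(\log C-R')\ \longrightarrow\ \frac{1-\cL(x)}{abx}.
\]
The function $(1-\cL(x))/(abx)$ is decreasing and tends to $1$ as $x\downarrow0$. So in this range both the numerator and the denominator in \eqref{relative}, divided by $ab\cosh T/4C$, lie between $(1-\cL(x))/(abx)-o(1)$ and $1$. Letting $R'\to\infty$ proves \eqref{relative}. \qed

\appendix
\section{Asymptotics of the kernel}

\begin{lemma}\label{LA}
Fix $a>0$. Suppose that $C\to\infty$, $k/C\to1$, $P\to1$, $p\to0$, $Cp\to\infty$, and that $\nu=l-k$ stays bounded. Then, with $b_{a,\eps}$ as in \eqref{b},
\begin{gather*}
p^{1/2}A_a(k,l;P,p)=\sum_{\eps=\pm1}b_{a,\eps}(\nu)\,(2Cp)^{-\ii\eps\nu}(1+p/P)^{\ii\eps l}+o(1),\\
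w_a(k,l)=2\pi|b_{a,\pm1}(\nu)|^2+o(1).
\end{gather*}
\end{lemma}

\begin{proof}
The second statement is Stirling's formula. For the first, put $\kappa=k+l$, $B=\frac a2+\ii\nu$ and $\tau=\log(1+p/P)$. By \cite[6.576.4]{GR}, the integral in \eqref{A} equals
\[
P^{-a/2}\,2^{a-3}\,\frac{|\Gamma(\frac a2+\ii\kappa)\Gamma(B)|^2}{\Gamma(a)}\;e^{\ii l\tau}\,{}_2F_1\big(\tfrac a2+\ii\kappa,B;a;-p/P\big).
\]
By Euler's integral, this is $P^{-a/2}2^{a-3}|\Gamma(\frac a2+\ii\kappa)|^2e^{\ii l\tau}\,\mathcal I$, where
\[
\mathcal I=\int_0^1t^{B-1}(1-t)^{\bar B-1}(1+tp/P)^{-a/2-\ii\kappa}\,\dd t .
\]
The substitution $1+tp/P=e^{\tau s}$ gives
\[
\mathcal I=\int_0^1s^{B-1}(1-s)^{\bar B-1}v(s)e^{-\ii\kappa\tau s}\,\dd s,
\]
where $v$ is holomorphic in $|s|<2$ and tends to $1$ uniformly there, because $\tau\to0$.

Deform the contour to the polygonal path through $0$, $-\ii$, $1-\ii$, $1$. We have $\kappa\tau\sim2Cp\to\infty$. The horizontal segment contributes $O(e^{-\kappa\tau})$. On the vertical segments we rescale the variable by $\kappa\tau$ and use dominated convergence. The result is
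\[
(\kappa\tau)^{a/2}\mathcal I=\Gamma(B)e^{-\ii\pi B/2}(\kappa\tau)^{-\ii\nu}+\Gamma(\bar B)e^{\ii\pi\bar B/2}(\kappa\tau)^{\ii\nu}e^{-\ii\kappa\tau}+o(1).
\]
Here $(\kappa\tau)^{\pm\ii\nu}$ can be replaced by $(2Cp)^{\pm\ii\nu}$, and $e^{\ii(l-\kappa)\tau}=e^{-\ii l\tau}+o(1)$. Finally, Stirling's formula gives
\[
(\mu(k)\mu(l))^{1/2}\,2^{a-3}|\Gamma(\tfrac a2+\ii\kappa)|^2\sim\frac{(4C)^a}{2\pi},
\]
while $(p\rho_a(p))^{1/2}(\kappa\tau)^{-a/2}\sim(4C)^{-a}\Gamma(a)^{-1/2}$. Multiplying these expressions proves the lemma.
\end{proof}

\end{document}
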